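\documentclass[reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\der}{\mathrm{d}}
\newcommand{\ML}{\mathcal{L}}
\newcommand{\Sym}{\mathcal{S}}
\newcommand{\Ham}{\mathbf{H}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newcommand{\gv}{\nabla^{\mathrm{v}}}
\newcommand{\gh}{\nabla^{\mathrm{h}}}
\DeclareMathOperator{\dv}{div^{v}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Min}{Min}
\DeclareMathOperator{\Op}{Op}
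\DeclareMathOperator{\re}{Re}

\title[Marked length spectrum in non-positive curvature]{Local marked length spectrum rigidity on manifolds of non-positive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Marked length spectrum, non-positive curvature, Pestov identity, inverse problems}
\subjclass[2020]{53C24, 53C22, 37D40, 58J40}

\begin{document}

\begin{abstract}
We prove that every closed Riemannian manifold of non-positive curvature is, up to isometry, a strict local minimizer of volume among metrics whose marked length spectrum is at least as large. It follows that the marked length spectrum determines the metric locally among non-positively curved metrics, with H\"older stability. The geodesic flow need not be Anosov, and the dimension and the rank are arbitrary. Most of the work goes into constructing a Lipschitz subsolution to a transport equation and proving a Pestov estimate that applies to it.
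\end{abstract}

\maketitle

\section{Introduction}

Can a manifold of non-positive curvature be perturbed without changing the lengths of its closed geodesics?
The marked length spectrum~$\ML_g$ of a metric~$g$ assigns to each non-trivial free homotopy class the least length of a loop in it.
Burns and Katok~\cite{BK85} conjectured that~$\ML_g$ determines a negatively curved metric up to isometry, and Croke~\cite[Question~6.8]{Cro04} asked whether longer closed geodesics force a larger volume.
Both questions are equally natural in non-positive curvature; see e.g.~\cite{Ham22}.
Guillarmou and Lefeuvre~\cite{GL19} answered them locally, near any metric of non-positive curvature \emph{whose geodesic flow is Anosov}.
We prove local results without this dynamical assumption.

The Anosov condition excludes most of what distinguishes non-positive curvature from negative curvature.
A manifold with~$\mathbb{Z}^2$ in its fundamental group carries no Anosov metric at all.
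This rules out products, graph manifolds, doubles of cusped hyperbolic manifolds of dimension at least three, and locally symmetric spaces of higher rank.
Without hyperbolicity we also lose the tools of~\cite{GL19}: structural stability, the positive Liv\v{s}ic theorem, and the Fredholm theory of the geodesic vector field.

We use convexity instead.
From Busemann functions we build a Lipschitz function on the unit sphere bundle that almost solves the linearized transport equation.
The usual Pestov estimate falls just short of giving information for a function of this size and regularity.
The missing gain comes from truncating the multiplier of the Pestov identity at high frequencies.

All manifolds in the statements are smooth, closed, connected and of dimension $n\ge2$, and all metrics are smooth.

\begin{theorem}
\label{thm:volume}
Let~$(M,g_0)$ have non-positive sectional curvature.
There is a neighborhood of~$g_0$ in the~$C^{500n}$ topology with the following property.
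If~$g$ is a metric in this neighborhood and $\ML_g\ge\ML_{g_0}$, then there is a diffeomorphism~$\Phi$ isotopic to the identity so that
\begin{equation}
\Vol(M,g)-\Vol(M,g_0)\ge\norm{\Phi^*g-g_0}_{L^2(M)}^2.
\end{equation}
In particular $\Vol(M,g)\ge\Vol(M,g_0)$, with equality only if~$g$ is isometric to~$g_0$.
\end{theorem}

The curvature of~$g$ is not restricted in theorem~\ref{thm:volume}.
When it is non-positive, the marked length spectrum alone determines the metric.

\begin{theorem}
\label{thm:rigidity}
Let~$(M,g_0)$ have non-positive sectional curvature.
There are $C>0$ and a neighborhood of~$g_0$ in the~$C^{500n}$ topology with the following property.
If~$g$ is a metric of non-positive sectional curvature in this neighborhood, then there is a diffeomorphism~$\Phi$ isotopic to the identity so that
\begin{equation}
\norm{\Phi^*g-g_0}_{L^2(M)}^2\le C\sup_{c}\left|\frac{\ML_g(c)}{\ML_{g_0}(c)}-1\right|.
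\end{equation}
In particular, if $\ML_g=\ML_{g_0}$, then $\Phi^*g=g_0$.
\end{theorem}

\begin{corollary}
\label{cor:finite}
A $C^\infty$-compact set of non-positively curved metrics on~$M$ contains only finitely many isometry classes of metrics with a given marked length spectrum.
\end{corollary}

\begin{remark}
We have not tried to optimize the exponent~$500n$, which is much larger than those of~\cite{GL19}.
The curvature assumption on~$g$ in theorem~\ref{thm:rigidity} is not needed for uniqueness if the two volumes agree (by theorem~\ref{thm:volume}) or if~$g_0$ is Anosov (by~\cite{GL19}).
We do not know whether it can always be dropped.
Our results are local and do not settle the global conjectures.
\end{remark}

\subsection{Related results}

On surfaces the marked length spectrum is known to determine the metric globally in negative and non-positive curvature~\cite{Ota90,Cro90,CFF92} and among Anosov metrics~\cite{GLP25}.
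In higher dimensions there is global rigidity among negatively curved metrics when one of them is locally symmetric~\cite{Ham99,BCG95}.
Conjugacy rigidity in higher rank was studied in~\cite{CEK96}.
A coarse form of rigidity, with rough isometry as the conclusion, holds for actions with contracting elements~\cite{WXY24}.

The volume inequality was proved for negatively curved surfaces and within a conformal class in~\cite{CD04}, and for Anosov surfaces with an arbitrary competitor in~\cite{CS26}.
For flat tori it follows from~\cite{BI95}.
Rigidity and non-rigidity results for the marked spectra of tori are given in~\cite{MNS26}.

Energy identities were applied to the linearized problem in negative curvature in~\cite{GK80,CS98}.
The form we use, localized in vertical frequency, is from~\cite{PSU15}.
The results closest to ours are those of~\cite{GL19} and their refinement~\cite{GKL22}, all of which require an Anosov flow.
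From~\cite{CDS00,GL19} we take the scheme of fixing a solenoidal gauge and combining a one-sided bound with the expansion of the volume.
Our subsolution replaces the sub-action of~\cite{LT05} used in~\cite{GL19}.
The high frequency estimate is a positive commutator argument in the spirit of~\cite{Mou81}.

\subsection{Preliminaries}

Norms, traces, divergences and exponential maps refer to~$g_0$ unless otherwise indicated.
An unlabeled norm~$\norm{\cdot}$ or inner product~$(\cdot,\cdot)$ is that of~$L^2$.
Constants, including those implicit in~$\lesssim$, depend only on~$(M,g_0)$ unless otherwise stated.

Let~$\tM$ be the universal cover and~$\Gamma$ the deck group.
The distances on~$\tM$ induced by~$g_0$ and~$g$ are~$d$ and~$d_g$.
For $\gamma\in\Gamma$ let~$\Min(\gamma)$ be the set where $p\mapsto d(p,\gamma p)$ is minimal.
The minimum is~$\ML_{g_0}([\gamma])$, or zero if~$\gamma$ is the identity.

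The geodesic flow~$\phi_t$ on the unit sphere bundle~$SM$ preserves the Liouville measure, and its generator is denoted by~$X$.
For a function~$u$ on~$SM$ we let $\nabla_xu(x,v)\in T_xM$ be the gradient in~$x$ with~$v$ parallel transported.
Thus $Xu=\ip{\nabla_xu}{v}$.

A symmetric $2$-tensor field~$h$ is solenoidal if $\operatorname{div}h=0$.
We always associate with~$h$ the function
\begin{equation}
f(x,v)\coloneqq\tfrac12h_x(v,v)
\end{equation}
on~$SM$.
Its integral is a positive constant multiple of $\int_M\tr h$.

\section{Proof of theorem~\ref{thm:volume}}
\label{sec:volume}

We reduce the theorem to four lemmas, whose proofs come later.
The curvature of~$g_0$ is non-positive throughout.
The first lemma is the standard choice of gauge~\cite{Ebi70,CDS00}; see appendix~\ref{app:gauge}.

\begin{lemma}[Solenoidal gauge]
\label{lma:gauge}
Let $m\ge2$.
For~$g$ close to~$g_0$ in~$C^{m+2}$ there is a diffeomorphism~$\Phi$ isotopic to the identity so that $h=\Phi^*g-g_0$ is solenoidal.
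Moreover $h\to0$ in~$C^m$ as $g\to g_0$ in~$C^{m+2}$.
\end{lemma}

The next two lemmas are proved in section~\ref{sec:cover}.
They turn the assumption on closed geodesics into a differential inequality.

\begin{lemma}[Coarse closing]
\label{lma:closing}
There is $C_0>0$ so that for all $x,y\in\tM$ there are $\gamma\in\Gamma$ and $p\in\Min(\gamma)$ with $d(p,x)\le C_0$ and $d(\gamma p,y)\le C_0$.
\end{lemma}

\begin{lemma}[Subsolution]
\label{lma:subsolution}
There is $c>0$ so that the following holds for all small $\eps>0$.
If $\abs{h}\le\eps$ on~$M$ and $\ML_{g_0+h}\ge\ML_{g_0}$, then there is a Lipschitz function~$U$ on~$SM$ with $\abs{U}\lesssim\eps^{1/2}$ and
\begin{equation}
\label{eq:subsolution}
XU+c\eps^{1/2}\abs{\nabla_xU}^2\le f+4\eps^2
\quad\text{almost everywhere.}
\end{equation}
\end{lemma}

The fourth lemma is linear and is proved in section~\ref{sec:bundle}.
What matters in it is that the exponent~$19/20$ is less than one.

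\begin{lemma}[Transport estimate]
\label{lma:transport}
Let~$h$ be smooth and solenoidal.
Suppose that $U\in H^1(SM)$ and $U',r\in L^2(SM)$ satisfy $X(U+U')=f-r$ as distributions.
Then for all $\lambda\ge\lambda_0(M,g_0)$
\begin{equation}
\label{eq:transport}
\begin{split}
\norm{h}^2\lesssim{}&
\norm{\nabla_xU}\norm{r}
+\lambda^{-1}\norm{\nabla_xU}^2
+\lambda^{19/20}\big(\norm{U'}^2+\norm{r}^2\big)
\\&
+\lambda^{-9/10}\norm{h}_{H^1}^2
+\lambda^{-10}\norm{U}^2.
\end{split}
\end{equation}
\end{lemma}

Both theorems rest on the following consequence of these lemmas.

\begin{lemma}
\label{lma:trace}
If~$h$ is smooth, solenoidal and small enough in~$C^{400n}$, and if $\ML_{g_0+h}\ge\ML_{g_0}$, then
\begin{equation}
\label{eq:trace}
\int_M\tr h\,\der V\ge\norm{h}^{2-1/200}.
\end{equation}
\end{lemma}

\begin{proof}
We may assume $h\ne0$.
Let $\eps=\norm{h}^{399/400}$ and $m=400n$.
The Gagliardo--Nirenberg inequality gives
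\begin{equation}
\norm{h}_{C^1}\lesssim\norm{h}^{1-\theta}\norm{h}_{C^m}^{\theta},
\qquad
\theta=\frac{1+n/2}{m+n/2}<\frac1{400},
\end{equation}
so $\norm{h}_{C^1}\le\eps$ when~$\norm{h}_{C^m}$ is small.
Suppose that~\eqref{eq:trace} fails, so that $\int_M\tr h<\eps^2$.

Take~$U$ from lemma~\ref{lma:subsolution} and put $\rho=f+4\eps^2-XU\ge0$.
As~$XU$ has integral zero, we have $\norm{\rho}_{L^1}\lesssim\eps^2$.
Integrating~\eqref{eq:subsolution} therefore gives
\begin{equation}
\norm{\nabla_xU}^2\lesssim\eps^{3/2}.
\end{equation}

We now average~$\rho$ along the flow.
For $1\le\tau\le\eps^{-1/2}$ let
\begin{equation}
\rho_\tau=\int_0^\tau\rho\circ\phi_t\,\der t,
\quad
U'=-\int_0^\tau\Big(1-\frac t\tau\Big)\rho\circ\phi_t\,\der t,
\quad
r=\frac{\rho_\tau}{\tau}-4\eps^2.
\end{equation}
Then $XU'=\rho-\rho_\tau/\tau$, and so $X(U+U')=f-r$.
By the fundamental theorem of calculus
$0\le\rho_\tau\le\tau(\eps+4\eps^2)+2\sup\abs{U}\lesssim\eps^{1/2}$
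almost everywhere.
Since also $\norm{\rho_\tau}_{L^1}\lesssim\tau\eps^2$, we get $\norm{\rho_\tau}^2\lesssim\tau\eps^{5/2}$.
Positivity of~$\rho$ gives $\abs{U'}\le\rho_\tau$, and thus
\begin{equation}
\norm{U'}^2\lesssim\tau\eps^{5/2}
\quad\text{and}\quad
\norm{r}^2\lesssim\tau^{-1}\eps^{5/2}.
\end{equation}
Lemma~\ref{lma:transport} yields
\begin{equation}
\norm{h}^2\lesssim
\tau^{-1/2}\eps^2+\lambda^{-1}\eps^{3/2}+\lambda^{19/20}\tau\eps^{5/2}+\lambda^{-9/10}\eps^2+\lambda^{-10}\eps.
\end{equation}
With $\tau=\eps^{-1/80}$ and $\lambda=\eps^{-81/160}$ every term on the right is at most~$\eps^{2+1/160}$.
Hence $\norm{h}\lesssim\norm{h}^{\frac{399}{400}\cdot\frac{321}{320}}$.
The exponent exceeds one, so this is impossible for small non-zero~$h$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:volume}]
Let $h=\Phi^*g-g_0$ be given by lemma~\ref{lma:gauge} with $m=400n$.
The metric $g_0+h$ has the same volume and marked length spectrum as~$g$.
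By lemma~\ref{lma:trace}
\begin{equation}
\Vol(M,g)-\Vol(M,g_0)
\ge\frac12\int_M\tr h\,\der V-C\norm{h}^2
\ge\frac12\norm{h}^{2-1/200}-C\norm{h}^2.
\end{equation}
This is at least~$\norm{h}^2$ when the neighborhood is small enough.
\end{proof}

\section{Proof of theorem~\ref{thm:rigidity}}

The curvature of~$g$ is used only to apply lemma~\ref{lma:closing} with the roles of the two metrics reversed.
This bounds the integral in~\eqref{eq:trace} from above.

\begin{proof}[Proof of theorem~\ref{thm:rigidity}]
Let $\vartheta=\sup\abs{\ML_g/\ML_{g_0}-1}$, and note that $\vartheta\lesssim\norm{g-g_0}_{C^0}$.
Apply lemma~\ref{lma:gauge} to $(1-\vartheta)^{-2}g$.
We get a non-positively curved metric $g_1=(1-\vartheta)^{-2}\Phi^*g=g_0+h$, where~$h$ is solenoidal and small in~$C^{400n}$, and
\begin{equation}
\ML_{g_0}\le\ML_{g_1}\le(1+3\vartheta)\ML_{g_0}.
\end{equation}

If~$p$ minimizes the $g_1$-displacement of~$\gamma$, then $d_{g_1}(p,\gamma p)\le(1+3\vartheta)d(p,\gamma p)$.
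Lemma~\ref{lma:closing} for~$(M,g_1)$ thus gives $d_{g_1}\le(1+3\vartheta)d+C_1$ on $\tM\times\tM$, with~$C_1$ depending on~$g_1$.
Geodesics of~$g_1$ minimize length in~$\tM$, so every $g_1$-geodesic of length~$\tau$ has $g_0$-length at least $(\tau-C_1)/(1+3\vartheta)$.

Average this over the Liouville measure of~$g_1$ and let $\tau\to\infty$.
We find that the mean of~$\abs{v}_{g_0}$ over the $g_1$-unit vectors is at least $(1+3\vartheta)^{-1}$.
The mean of $\abs{v}_{g_0}^2=1-h(v,v)$ is then at least $1-6\vartheta$, whence $\int_M\tr_{g_1}h\,\der V_{g_1}\lesssim\vartheta$.
Together with lemma~\ref{lma:trace} this gives
\begin{equation}
\norm{h}^{2-1/200}\le\int_M\tr h\,\der V\lesssim\vartheta+\norm{h}^2.
\end{equation}
For small~$h$ it follows that $\norm{h}^2\lesssim\vartheta$.
Finally, $\norm{\Phi^*g-g_0}\lesssim\norm{h}+\vartheta$.
\end{proof}

\begin{proof}[Proof of corollary~\ref{cor:finite}]
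Each~$\ML_g(c)$ is continuous in~$g$, so the metrics with a given marked length spectrum form a compact subset.
It is covered by finitely many of the neighborhoods of theorem~\ref{thm:rigidity} centered at its points, and each of these meets it in a single isometry class.
\end{proof}

\section{Spherical harmonics, symbols and operators}
\label{sec:operators}

Here we collect the tools needed for lemma~\ref{lma:transport}.
Functions may be complex valued.

\subsection{Spherical harmonics}

Let~$\gv$ and~$\dv$ be the gradient and the divergence on the fibers of~$SM$.
Write $\nabla_xu=(Xu)v+\gh u$ and $Rw=R(w,v)v$.
We use the commutator formulas
\begin{equation}
\label{eq:commutators}
[X,\gv]=-\gh,
\quad
[X,\gh]=R\gv,
\quad
[X,\Delta]=2\dv\gh+(n-1)X,
\end{equation}
where $\Delta=-\dv\gv$, and the Pestov identity
\begin{equation}
\label{eq:pestov}
\norm{\gv Xu}^2=\norm{X\gv u}^2-(R\gv u,\gv u)+(n-1)\norm{Xu}^2.
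\end{equation}
For these see~\cite[Sections~2 and~3]{PSU15}.

Let~$\Omega_k$ consist of the smooth functions with $\Delta u=k(k+n-2)u$, and write $u=\sum_ku_k$ for the corresponding expansion.
The degree operator~$\Lambda$ is defined by $\Lambda u_k=ku_k$.
We have $X=X_++X_-$ with $X_\pm\colon\Omega_k\to\Omega_{k\pm1}$, so $[\Lambda,X]=X_+-X_-$.

Fix finitely many vector fields~$Y_j$ on~$M$ with $\sum_j\ip{Y_j}{w}^2=\abs{w}^2$ for all $w\in TM$, and let~$Z_j$ be their horizontal lifts.
Then $\abs{\nabla_xu}^2=\sum_j\abs{Z_ju}^2$.
The flow of~$Z_j$ maps fibers isometrically to fibers, so~$Z_j$ commutes with functions of~$\Lambda$.
Hence
\begin{equation}
\label{eq:Xpm}
\norm{X_+u}^2+\norm{X_-u}^2=\sum_k\norm{Xu_k}^2\le\sum_k\norm{\nabla_xu_k}^2=\norm{\nabla_xu}^2.
\end{equation}

We also need the inequality of~\cite[Section~5]{PSU15}, in the form
\begin{equation}
\label{eq:beurling}
\norm{X_-u}^2\le(1+k^{-3})\norm{X_+u}^2
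\quad\text{for }u\in\Omega_k,\ k\ge2.
\end{equation}
We recall its derivation.
By~\eqref{eq:commutators} we have $\dv\gh u=-(k+n-1)X_+u+(k-1)X_-u$.
Substituting $X\gv=\gv X-\gh$ in~\eqref{eq:pestov} and using $R\le0$ gives
\begin{equation}
\begin{split}
(2k+n-1)&\norm{X_+u}^2-(2k+n-3)\norm{X_-u}^2
\ge\norm{\gh u}^2
\\&
\ge\norm{\Delta^{-1/2}\dv\gh u}^2
=\tfrac{k+n-1}{k+1}\norm{X_+u}^2+\tfrac{k-1}{k+n-3}\norm{X_-u}^2.
\end{split}
\end{equation}
This is~\eqref{eq:beurling} with the constant $1-\frac{(n-2)(n-4)}{(k+1)(k+n-2)(2k+n-4)}\le1+k^{-3}$.

\subsection{The flow on covectors}

A covector~$\xi$ at $(x,v)\in SM$ has a horizontal part $\xi_x\in T_xM$ and a vertical part $\xi_v\in v^\perp$.
Let~$\xi_x^\perp$ be the component of~$\xi_x$ normal to~$v$.
Let~$\Ham$ be the generator of the lift of~$\phi_t$ to~$T^*SM$.
By~\eqref{eq:commutators} the covariant derivatives along its orbits are $\dot\xi_v=-\xi_x^\perp$ and $\dot\xi_x=R\xi_v$.
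For $\xi_v\ne0$ define $s=\ip{\xi_x}{\xi_v}/\abs{\xi_v}$.
Then $\abs{s}\le\abs{\xi_x^\perp}$ and
\begin{equation}
\label{eq:flow}
\Ham\abs{\xi_v}=-s,
\quad
\Ham\abs{\xi_x}=\frac{\ip{R\xi_v}{\xi_x}}{\abs{\xi_x}},
\quad
\Ham s=\frac{\ip{R\xi_v}{\xi_v}-\abs{\xi_x^\perp}^2+s^2}{\abs{\xi_v}}\le0.
\end{equation}
The last inequality expresses the convexity of the norm of a Jacobi field.

\subsection{Pseudodifferential operators}
\label{subsec:calculus}

Let~$\lambda$ be large and put
\begin{equation}
a=\lambda^{19/20}
\quad\text{and}\quad
N=\lambda^{9/10}=a^2/\lambda.
\end{equation}
For a power~$m$ of~$\lambda$, let~$\Sym(m)$ be the class of $\lambda$-dependent smooth functions $p(z,\xi)$ on~$T^*SM$ that are supported in $\{\abs{\xi}\le C\lambda\}$ and satisfy in coordinates
\begin{equation}
\label{eq:symbol}
\abs{\partial_z^\alpha\partial_\xi^\beta p}\le C_{\alpha\beta}\,m\,\lambda^{(\abs{\alpha}+\abs{\beta})/5-\abs{\beta}}.
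\end{equation}
An operator is negligible if its kernel is~$O(\lambda^{-\infty})$ in~$C^\infty$.
Let~$\Psi(m)$ be the class of operators with full symbols in~$\Sym(m)$, modulo negligible ones.
We say that an operator is supported in a set if its full symbols are~$O(\lambda^{-\infty})$ with all derivatives outside the set.

After rescaling~$\xi$, this is the compactly microlocalized semiclassical calculus of type~$S_{1/5}$ with parameter~$1/\lambda$; see~\cite[Chapters~4 and~14]{Zwo12} and~\cite[Section~3]{DG14}.
It has the following properties.
\begin{enumerate}[label=S\arabic*:, ref=S\arabic*]
\item\label{s1}
Operators in~$\Psi(m)$ have $L^2$ norm~$O(m)$ and a principal symbol defined modulo $\Sym(m\lambda^{-3/5})$.
Under composition the classes and the principal symbols multiply and the supports intersect.
The adjoint has the conjugate principal symbol.
A vector field~$Z$ composes like an element of~$\Psi(\lambda)$ with symbol~$i\xi(Z)$.
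\item\label{s2}
Each $p\in\Sym(m)$ has a quantization $\Op(p)\in\Psi(m)$ supported in the support of~$p$.
It is self-adjoint if~$p$ is real, and its full symbol is $1+O(\lambda^{-\infty})$ on the interior of $\{p=1\}$.
\item\label{s3}
If $P\in\Psi(m)$ and~$Z$ is a vector field, then $[Z,P]\in\Psi(m\lambda^{1/5})$.
If~$P$ has principal symbol~$p$, then~$[X,P]$ has principal symbol~$\Ham p$ modulo $\Sym(m\lambda^{-2/5})$.
\item\label{s4}
If $P\in\Psi(m)$ has a non-negative principal symbol, then the sharp G\aa rding inequality $\re(Pw,w)\ge-Cm\lambda^{-3/5}\norm{w}^2$ holds.
\end{enumerate}

Fix a smooth non-increasing function $\chi\colon[0,\infty)\to[0,1]$ that equals~$1$ on~$[0,1]$ and~$0$ on~$[2,\infty)$, and define
\begin{equation}
T=\chi(\Lambda/\lambda),
\quad
T_0=\chi(\Lambda/N),
\quad
t=\chi(\abs{\xi_v}/\lambda),
\quad
t_0=\chi(\abs{\xi_v}/N).
\end{equation}
In a local orthonormal frame~$\Lambda$ acts only on the factor~$S^{n-1}$, as the first order operator $(\Delta+(n-2)^2/4)^{1/2}-(n-2)/2$.
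By the functional calculus on the sphere~\cite[Theorem~14.9]{Zwo12}, the operators~$T$, $T_0$ and $\Lambda'=\Lambda(1-\chi(4\Lambda/N))$ are pseudodifferential in that factor.
Since $N\ge\lambda^{4/5}$, their symbols satisfy~\eqref{eq:symbol} on $\{\abs{\xi}\le C\lambda\}$ with $m=1$, $1$ and~$\lambda$, respectively.
The rules above therefore apply to them in any product containing a factor from some~$\Psi(m)$.
The principal symbols of~$T$ and~$T_0$ are~$t$ and~$t_0$, and~$T$ is supported in $\{\abs{\xi_v}\le2\lambda\}$.
As~$X$ changes the degree by one, we have $(1-T_0)[\Lambda,X]=(1-T_0)[\Lambda',X]$.
In such products this operator behaves like an element of~$\Psi(\lambda^{6/5})$ with principal symbol $(1-t_0)s$.

\begin{lemma}
\label{lma:elliptic}
If $P\in\Psi(m)$ is supported in $\{\abs{\xi_x}\ge a/4\}$, then for $w\in H^1(SM)$
\begin{equation}
\norm{Pw}\lesssim\frac ma\norm{\nabla_xw}+O(\lambda^{-\infty})\norm{w}.
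\end{equation}
\end{lemma}

\begin{proof}
Take a principal symbol~$p$ supported in $\{\abs{\xi_x}\ge a/8\}$ and let
\begin{equation}
\label{eq:division}
p_j=-ip\,\xi(Z_j)\abs{\xi_x}^{-2}\in\Sym(m/a).
\end{equation}
Then $P-\sum_j\Op(p_j)Z_j$ belongs to $\Psi(ma^{-1}\lambda^{2/5})=\Psi(m\lambda^{-11/20})$ and has the same support property as~$P$.
Iterating gives the claim.
\end{proof}

\section{Lemmas on the universal cover}
\label{sec:cover}

\subsection{Closing geodesic segments}

To prove lemma~\ref{lma:closing} we correct a long group element by a fixed one so that its axis passes near a base point.
This device goes back to~\cite{Bal82} in rank one and to~\cite{AMS95} for linear groups.

We use the structure theory of closed manifolds of non-positive curvature, that is, rank rigidity~\cite{Bal85,BS87} combined with the splitting theorems of~\cite{Ebe82a,Ebe82b,Ebe83}.
It provides an isometric splitting $\tM=\R^k\times M_1\times\dots\times M_l$, possibly with $k=0$ or $l=0$, and a subgroup $\Gamma'\subset\Gamma$ of finite index that preserves the factors, with the following properties:
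\begin{itemize}
\item $\Gamma'$ acts on~$\R^k$ by translations, and its elements acting trivially on $\prod_iM_i$ form a lattice in~$\R^k$.
\item The image of~$\Gamma'$ in $\prod_i\operatorname{Isom}(M_i)$ is a product of discrete cocompact groups~$\Gamma_i$.
\item For each~$i$, either~$M_i$ is a symmetric space of non-compact type, or $M_i/\Gamma_i$ is a rank one manifold of dimension at least two.
\end{itemize}

In the rank one case we use three facts from~\cite{Bal82} and~\cite[Section~III.3]{Bal95}.
Let~$\mathcal{O}$ be the non-empty set of pairs of end points at infinity of geodesics that bound no flat half-plane, and let~$o$ be a base point.
\begin{enumerate}[(a)]
\item The set~$\mathcal{O}$ is open.
\item If isometries~$\gamma_j$ satisfy $(\gamma_j^{-1}o,\gamma_jo)\to(\eta,\xi)\in\mathcal{O}$, then for large~$j$ they have axes that meet a fixed ball.
\item Every orbit of the deck group in the boundary at infinity is dense.
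\end{enumerate}

\begin{proof}[Proof of lemma~\ref{lma:closing}]
It is enough to prove the claim for each pair $(M_i,\Gamma_i)$.
Indeed, the minimal set of a product isometry is the product of the minimal sets, and that of a translation is all of~$\R^k$.
We may thus first choose the components in the groups~$\Gamma_i$, lift their product to~$\Gamma'$, and then adjust the translation by an element of the lattice.

We now work in one factor and drop the index.
Suppose the claim fails.
Then there are pairs $(x_j,y_j)$ for which the best constant tends to infinity.
This constant is invariant under~$\Gamma$, and it changes by at most the distance by which the points are moved.
By cocompactness we may take $(x_j,y_j)=(o,\gamma_jo)$ with $\gamma_j\in\Gamma$.
Here $d(o,\gamma_jo)\to\infty$, as the identity would otherwise do.
To reach a contradiction it suffices to find, along a subsequence,
\begin{equation}
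\label{eq:goal}
\theta\in\Gamma
\quad\text{and a bounded sequence}\quad
p_j\in\Min(\gamma_j\theta),
\end{equation}
because $d(\gamma_j\theta p_j,\gamma_jo)=d(\theta p_j,o)$ is then bounded as well.

\emph{Rank one.}
We may assume $\gamma_jo\to\xi$ and $\gamma_j^{-1}o\to\eta$.
The projection of~$\mathcal{O}$ to the second factor is open, invariant and non-empty, so by~(c) it is the whole boundary.
By~(a) and~(c) there is $\theta\in\Gamma$ with $(\theta^{-1}\eta,\xi)\in\mathcal{O}$.
Fact~(b) applied to~$\gamma_j\theta$ gives~\eqref{eq:goal}.

\emph{Symmetric spaces.}
Let~$\mathsf{G}$ be the identity component of the isometry group.
Passing to a subgroup of finite index, we may assume $\Gamma\subset\mathsf{G}$.
Fix a maximal flat $e^{\mathfrak{a}}o$ and a positive Weyl chamber in~$\mathfrak{a}$.
Let~$\mathsf{Z}$ be the centralizer of~$\mathfrak{a}$, and let $\mathsf{P}^\pm=\mathsf{Z}\mathsf{N}^\pm$ be the corresponding opposite minimal parabolic subgroups, with $\mathsf{N}^\pm=\exp\mathfrak{n}^\pm$.

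Write $\gamma_j=k_je^{H_j}l_j$, where~$k_j$ and~$l_j$ fix~$o$ and~$H_j$ is in the closed chamber.
We may assume that $\alpha(H_j)\to\infty$ for every positive root~$\alpha$.
To arrange this, add to~$H_j$ a multiple of a fixed interior vector of the chamber, growing slowly compared to the best constant.
Then move the resulting point back to the orbit~$\Gamma o$, which changes the chamber component by a bounded amount.
We may also assume $k_j\to k$ and $l_j\to l$.

The set $\mathsf{N}^-\mathsf{P}^+$ is Zariski open in~$\mathsf{G}$, and~$\Gamma$ is Zariski dense by the Borel density theorem.
Choose $\theta\in\Gamma$ with $w\coloneqq l\theta k\in\mathsf{N}^-\mathsf{P}^+$.
Then
\begin{equation}
\zeta_j\coloneqq k_j^{-1}\gamma_j\theta k_j=e^{H_j}w_j,
\quad\text{where}\quad
w_j=l_j\theta k_j\to w.
\end{equation}
In the chart~$\mathfrak{n}^-$ of $\mathsf{G}/\mathsf{P}^+$ the element~$e^{H_j}$ acts as a linear map whose norm tends to zero.
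For large~$j$ the elements~$w_j$ map a small closed ball around the origin into a fixed bounded subset of this chart.
By Brouwer's theorem~$\zeta_j$ has a fixed point in $\mathsf{G}/\mathsf{P}^+$, and these points converge to the coset~$\mathsf{P}^+$.

Since $w^{-1}\in\mathsf{N}^+\mathsf{P}^-$, the coset $w^{-1}\mathsf{P}^-$ lies in the chart~$\mathfrak{n}^+$ of $\mathsf{G}/\mathsf{P}^-$.
On a closed ball around it the maps $\zeta_j^{-1}=w_j^{-1}e^{-H_j}$ converge uniformly to the constant $w^{-1}\mathsf{P}^-$.
So the~$\zeta_j$ also have fixed points converging to $w^{-1}\mathsf{P}^-$.

The pair $(\mathsf{P}^+,w^{-1}\mathsf{P}^-)$ is in the $\mathsf{G}$-orbit of $(\mathsf{P}^+,\mathsf{P}^-)$, which is open.
Hence there is a bounded sequence $b_j\in\mathsf{G}$ with $b_j^{-1}\zeta_jb_j\in\mathsf{P}^+\cap\mathsf{P}^-=\mathsf{Z}$.
Every element of~$\mathsf{Z}$ acts on the flat $e^{\mathfrak{a}}o$ by a translation and so has~$o$ in its minimal set.
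Thus~\eqref{eq:goal} holds with $p_j=k_jb_jo$.
\end{proof}

\subsection{Comparison of distances}

Lemma~\ref{lma:closing} shows at once that $\ML_g\ge\ML_{g_0}$ implies $d_g\ge d-C$.
Convexity makes the error small.

\begin{lemma}
\label{lma:distance}
Let $g=g_0+h$, where $\abs{h}\le\eps$ and~$\eps$ is small.
If $\ML_g\ge\ML_{g_0}$, then $d_g\ge d-C\eps^{1/2}$ on $\tM\times\tM$.
\end{lemma}

\begin{proof}
Let $x\ne y$, and extend the geodesic segment between them by $\tau=\eps^{-1/2}$ at both ends to get points~$x'$ and~$y'$.
Lemma~\ref{lma:closing} gives $p\in\Min(\gamma)$ and $q=\gamma p$ within distance~$C_0$ of~$x'$ and~$y'$, respectively.
By assumption $d_g(p,q)\ge\ML_g([\gamma])\ge d(p,q)$.

The maps~$\exp_x^{-1}$ and~$\exp_y^{-1}$ are $1$-Lipschitz.
Therefore the broken geodesic $pxq$ turns at~$x$ by an angle $\theta_1\lesssim1/\tau$, and the broken geodesic $xyq$ turns at~$y$ by an angle $\theta_2\lesssim1/\tau$.
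Convexity of $d(q,\cdot)$ and $d(x,\cdot)$ gives
\begin{equation}
d(p,q)\ge d(x,q)+d(p,x)\cos\theta_1,
\qquad
d(x,q)\ge d(x,y)+d(y,q)\cos\theta_2.
\end{equation}
The sum $\ell=d(p,x)+d(y,q)$ is~$O(\tau)$, so $d(p,q)\ge d(x,y)+\ell-C/\tau$.
Consequently
\begin{equation}
d_g(x,y)\ge d_g(p,q)-(1+\eps)\ell\ge d(x,y)-C/\tau-C\eps\tau,
\end{equation}
which is the claim.
\end{proof}

\subsection{The subsolution}

Recall that a Busemann function~$\beta$ on~$\tM$ is convex and~$C^1$ with $\abs{\nabla\beta}=1$.
For each unit vector~$(x,v)$ there is one with $\nabla\beta(x)=v$.

\begin{proof}[Proof of lemma~\ref{lma:subsolution}]
Let $g=g_0+h$, let $\delta=C\eps^{1/2}$ be the error in lemma~\ref{lma:distance}, and put $\mu=\eps^2/(2\delta)$.
For a Busemann function~$\beta$ of~$g_0$ define
\begin{align}
\beta^g(x)&=\inf_{z\in\tM}\big(\beta(z)+d_g(z,x)\big),
\\
\label{eq:legendre}
\beta^*(x,v)&=\max_{y\in T_x\tM}\Big(\ip{v}{y}-\beta(\exp_xy)-\frac\mu2\abs{y}^2\Big).
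\end{align}
Let $U_\beta=\beta^g+\beta^*$ and $U=\inf_\beta U_\beta$, the infimum being over all Busemann functions.

The function~$\beta^g$ is $1$-Lipschitz for~$d_g$, and $\beta-\delta\le\beta^g\le\beta$ by lemma~\ref{lma:distance}.
Taking $y=0$ shows that $\beta^*(x,v)\ge-\beta(x)$.
By convexity equality holds when $\nabla\beta(x)=v$.
Hence $-\delta\le U\le0$.
Maximizers in~\eqref{eq:legendre} satisfy $\abs{y}\le4/\mu$, so for fixed~$\eps$ the functions~$U_\beta$ are uniformly Lipschitz.
The function~$U$ is $\Gamma$-invariant and descends to a Lipschitz function on~$SM$.

We first prove~\eqref{eq:subsolution} for~$U_\beta$ at any point~$(x,v)$ where $U_\beta<\delta$ and both~$\beta^g$ and~$\beta^*$ are differentiable.
Let~$y$ be a maximizer in~\eqref{eq:legendre} and put $z=\exp_xy$.
On the line $\sigma\mapsto\sigma y$ the function being maximized is a concave function minus $\mu\sigma^2\abs{y}^2/2$, and its maximum is at $\sigma=1$.
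Comparing with $\sigma=0$ gives
\begin{equation}
\frac\mu2\abs{y}^2\le\beta^*(x,v)+\beta(x)\le U_\beta(x,v)+\delta\le2\delta.
\end{equation}
Thus
\begin{equation}
\label{eq:y}
\mu^2\abs{y}^2\le2\eps^2
\quad\text{and}\quad
\abs{y}\lesssim\eps^{-1/2}.
\end{equation}
The first order condition at~$y$ is $v-\mu y=(\der_y\exp_x)^*\nabla\beta(z)$.
All singular values of $\der_y\exp_x$ are at least one, so $\abs{v-\mu y}\ge1$.
This means that
\begin{equation}
\label{eq:vy}
\mu\ip{v}{y}\le\tfrac12\mu^2\abs{y}^2\le\eps^2.
\end{equation}

With~$z$ fixed, the smooth function
\begin{equation}
(x',v')\mapsto\ip{v'}{\exp_{x'}^{-1}z}-\beta(z)-\frac\mu2d(x',z)^2
\end{equation}
touches~$\beta^*$ from below at~$(x,v)$, so the two have the same differential there.
Write the Hessian of $\frac12d(\cdot,z)^2$ at~$x$ as $I+B$.
If the curvature is at least~$-\kappa^2$, Hessian comparison gives $0\le B\le\kappa\abs{y}I$.
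The gradient of $\frac12d(\cdot,z)^2$ at~$x'$ is $-\exp_{x'}^{-1}z$.
With $\omega=\nabla\beta^g(x)$ we therefore have
\begin{equation}
\label{eq:gradient}
\nabla_xU_\beta=(\omega-v)-Bv+\mu y.
\end{equation}

The Lipschitz bound for~$\beta^g$ gives $\abs{\omega}^2\le\abs{\omega}_g\le\frac12(1+\abs{\omega}_g^2)$, whence $\abs{\omega}^2\le1+h(\omega,\omega)$.
For $\eps\le1/4$ we also have $h(\omega,\omega)\le h(v,v)+4\eps^2+\frac12\abs{\omega-v}^2$.
It follows that
\begin{equation}
\ip{\omega-v}{v}=\tfrac12\big(\abs{\omega}^2-1-\abs{\omega-v}^2\big)\le f+2\eps^2-\tfrac14\abs{\omega-v}^2.
\end{equation}
Together with~\eqref{eq:vy} and~\eqref{eq:gradient} this yields
\begin{equation}
XU_\beta\le f+3\eps^2-\tfrac14\abs{\omega-v}^2-\ip{Bv}{v}.
\end{equation}
On the other hand $\abs{Bv}^2\le\kappa\abs{y}\ip{Bv}{v}$, so by~\eqref{eq:y} and~\eqref{eq:gradient}
\begin{equation}
\abs{\nabla_xU_\beta}^2\lesssim\abs{\omega-v}^2+\eps^{-1/2}\ip{Bv}{v}+\eps^2.
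\end{equation}
The last two inequalities give~\eqref{eq:subsolution} for~$U_\beta$ with a small constant~$c$.

It remains to pass to the infimum.
As the functions~$U_\beta$ are continuous, there is a sequence~$(\beta_i)$ so that $U^j=\min_{i\le j}U_{\beta_i}$ decreases to~$U$.
The convergence is locally uniform by Dini's theorem, so on a given bounded open set $U^j<\delta$ for large~$j$.
Almost everywhere the differential of~$U^j$ equals that of some~$U_{\beta_i}$ attaining the minimum.
Hence~$U^j$ satisfies~\eqref{eq:subsolution} on this set.
The differentials of~$U^j$ are bounded and converge weakly to that of~$U$.
Inequality~\eqref{eq:subsolution} is convex in the differential, so it holds in the limit.
\end{proof}

\section{Lemmas on the sphere bundle}
\label{sec:bundle}

\subsection{A Pestov inequality}

Define weights
\begin{equation}
c(k)=\prod_{j=0}^\infty\big(1+(k+1+2j)^{-3}\big)^{-1}
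\quad\text{for }k\ge4
\end{equation}
and $c(k)=0$ for $k\le3$.
They satisfy $\abs{c(k)-1}\lesssim k^{-2}$.
Let $S=c(\Lambda)[\Lambda,X]$.
By~\eqref{eq:Xpm} we have $\norm{SV}\le\norm{[\Lambda,X]V}\lesssim\norm{\nabla_xV}$.

\begin{lemma}
\label{lma:pestov}
If~$h$ is solenoidal and $V\in C^\infty(SM)$, then
\begin{equation}
\norm{h}^2\lesssim\re(SV,XV-f)+\norm{XV-f}^2.
\end{equation}
\end{lemma}

\begin{proof}
Since $f\in\Omega_0\oplus\Omega_2$, we have $(SV,f)=0$.
For $k\ge4$ the weights satisfy $c(k)(1+(k+1)^{-3})=c(k+2)$.
By~\eqref{eq:beurling} the following sum is thus bounded below by a telescoping one:
\begin{equation}
\label{eq:telescope}
\begin{split}
\re(SV,XV-f)
&=\sum_{k\ge4}c(k)\big(\norm{X_+V_{k-1}}^2-\norm{X_-V_{k+1}}^2\big)
\\&
\ge c(4)\norm{X_+V_3}^2
\gtrsim\norm{X_-V_3}^2.
\end{split}
\end{equation}

Let $f'=h(v,v)-\frac{1}{n+2}\tr h$.
For any symmetric $2$-tensor~$h'$ the integral of $h'(v,v)f'$ over a fiber is a fixed positive multiple of~$\ip{h'}{h}$.
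Hence $(f,f')$ is a positive multiple of~$\norm{h}^2$.
The function~$XV_1$ comes from the symmetrized derivative of a one-form, so $(XV_1,f')=0$ because~$h$ is solenoidal.
Therefore
\begin{equation}
(f,f')=(X_-V_3,f')-(XV-f,f'),
\end{equation}
and $\norm{h}\lesssim\norm{X_-V_3}+\norm{XV-f}$.
Now use~\eqref{eq:telescope}.
\end{proof}

\subsection{The transport estimate}

We apply lemma~\ref{lma:pestov} to $U+U'$ cut off to horizontal frequencies up to~$a$ and vertical frequencies up to~$\lambda$.
The horizontal cutoff produces a term that is too large to be estimated directly.
We bound it with a second multiplier, which continues~$S$ past the cutoff but has size only~$a$.

\begin{proof}[Proof of lemma~\ref{lma:transport}]
Let $u=U+U'$ and $F=\norm{h}_{H^1}$, and define
\begin{align}
W&=\norm{\nabla_xU}+a\norm{U'}+\lambda^{-5}\norm{U},
\\
\mathcal{E}&=W(\norm{r}+F/a)+W^2/\lambda+a\norm{U'}^2+\norm{r}^2+F^2/a^2.
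\end{align}
We have $WF/a\le W^2/\lambda+\lambda^{-9/10}F^2$, and so~$\mathcal{E}$ is bounded by a constant times the right-hand side of~\eqref{eq:transport}.
We will show that $\norm{h}^2\lesssim\mathcal{E}$.
Using lemma~\ref{lma:elliptic} for~$U$ and~\ref{s1} for~$U'$, we have
\begin{equation}
\label{eq:high}
\norm{Pu}\lesssim mW/a
\quad\text{if $P\in\Psi(m)$ is supported in $\{\abs{\xi_x}\ge a/4\}$.}
\end{equation}

\emph{Step 1: The cutoff.}
Let
\begin{equation}
q=\chi(\abs{\xi_x}/a),
\qquad
Q=\Op\big(q\,\chi(\abs{\xi_v}/(4\lambda))\big)\in\Psi(1),
\qquad
V=QTu.
\end{equation}
The function~$V$ is smooth.
The second factor in the symbol of~$Q$ equals one on a neighborhood of the support of~$T$.

We have $Z_jQ\in\Psi(a)$ and $Z_jQTU=QTZ_jU+[Z_j,Q]TU$.
The operator $[Z_j,Q]T\in\Psi(\lambda^{1/5})$ is supported in $\{\abs{\xi_x}\ge a\}$.
By lemma~\ref{lma:elliptic} it follows that
\begin{equation}
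\label{eq:SV}
\norm{SV}\le\norm{[\Lambda,X]V}\lesssim\norm{\nabla_xV}\lesssim W.
\end{equation}

Since $Tf=f$, we can write $XV-f=r'+Du$, where
\begin{equation}
r'=(Q-1)f-QTr+Q[X,T]u
\quad\text{and}\quad
D=[X,Q]T.
\end{equation}
The full symbol of~$Q$ is $1+O(\lambda^{-\infty})$ on $\{\abs{\xi}<a\}$, so $\norm{(Q-1)f}\lesssim F/a$.
As $\chi(k/\lambda)$ changes by~$O(1/\lambda)$ when~$k$ changes by one, inequality~\eqref{eq:Xpm} gives $\norm{[X,T]U}\lesssim\norm{\nabla_xU}/\lambda$.
By~\eqref{eq:flow} and~\ref{s3} the symbol of $Q[X,T]$ is $-qs\chi'(\abs{\xi_v}/\lambda)/\lambda$ modulo $\Sym(\lambda^{-2/5})$.
Thus $Q[X,T]\in\Psi(a/\lambda)$, which takes care of~$U'$.
Altogether
\begin{equation}
\label{eq:rprime}
\norm{r'}\lesssim F/a+\norm{r}+W/\lambda.
\end{equation}

The operator~$D$ is supported in $\{a\le\abs{\xi_x}\le2a\}$.
Its symbol is $t\,\Ham q$ modulo $\Sym(\lambda^{-2/5})$, where
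\begin{equation}
\Ham q=\chi'(\abs{\xi_x}/a)\frac{\ip{R\xi_v}{\xi_x}}{a\abs{\xi_x}}.
\end{equation}
Hence $D\in\Psi(\lambda/a)$ and $T_0D\in\Psi(N/a)$, and~\eqref{eq:high} gives
\begin{equation}
\label{eq:D}
\norm{Du}\lesssim\lambda^{-9/10}W
\quad\text{and}\quad
\norm{T_0Du}\lesssim W/\lambda.
\end{equation}

Now apply lemma~\ref{lma:pestov}, splitting $XV-f=(r'+T_0Du)+(1-T_0)Du$.
In the pairing with the last term we may replace~$S$ by~$[\Lambda,X]$, since $(1-T_0)(c(\Lambda)-1)$ has norm~$O(N^{-2})$.
By~\eqref{eq:SV}, \eqref{eq:rprime} and~\eqref{eq:D} we obtain
\begin{equation}
\label{eq:step1}
\norm{h}^2\lesssim\re(B_0u,u)+C\mathcal{E},
\quad\text{where}\quad
B_0=D^*(1-T_0)[\Lambda,X]QT.
\end{equation}
The operator~$B_0$ is supported in $\{\abs{\xi_x}\ge a\}$.
Regarding~$D$ as an element of~$\Psi(\lambda^{1/5})$, we see from subsection~\ref{subsec:calculus} that $B_0\in\Psi(\lambda^{7/5})$ with principal symbol
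\begin{equation}
b_0=(1-t_0)\,t^2s\,q\,\Ham q.
\end{equation}

\emph{Step 2: The bounded multiplier.}
Fix a smooth, odd, non-decreasing function~$\psi$ with $\psi(\sigma)=\sigma$ for $\abs{\sigma}\le2$ that is constant on~$[3,\infty)$.
Let $t_1=\chi(\abs{\xi_x}/\lambda)$ and
\begin{equation}
e=(1-t_0)\,(1-q^2)\,t^2t_1^2\;a\psi(s/a).
\end{equation}
On the support of~$e$ we have $\abs{\xi_v}\ge N$ and $\abs{\xi}\le4\lambda$.
There a derivative of~$s/a$ of order $j\ge1$ in~$\partial_z$ and~$\lambda\partial_\xi$ is $O((\lambda/a)(\lambda/N)^j)=O(\lambda^{j/5})$.
Thus $e\in\Sym(a)$.

The operator $E=\Op(e)$ is self-adjoint, smoothing, and supported in $\{\abs{\xi_x}\ge a\}$.
Let $B_1=\frac12[E,X]\in\Psi(a\lambda^{1/5})$.
Since~$X$ is skew-adjoint,
\begin{equation}
(B_1u,u)=\re(Eu,Xu)=\re(Eu,f-r).
\end{equation}
Choose $J\in\Psi(1)$ supported in $\{\abs{\xi_x}\ge a/4\}$ with full symbol $1+O(\lambda^{-\infty})$ on $\{\abs{\xi_x}\ge a/2,\ \abs{\xi}\le8\lambda\}$.
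Then $E-J^*E$ is negligible, and $\norm{Jf}\lesssim F/a$ by lemma~\ref{lma:elliptic}.
By~\eqref{eq:high} we have $\norm{Eu}\lesssim W$, so
\begin{equation}
\label{eq:step2}
\abs{(B_1u,u)}\lesssim W(\norm{r}+F/a)\le\mathcal{E}.
\end{equation}

\emph{Step 3: Comparison of the symbols.}
The principal symbol of~$B_1$ is $b_1=-\frac12\Ham e$.
The product rule splits it into four terms, which we examine using~\eqref{eq:flow}.
\begin{itemize}
\item The derivative of $1-t_0$ gives a non-negative multiple of $-\chi'(\abs{\xi_v}/N)\,s\,\psi(s/a)$, which is non-negative.
\item The derivative of $\psi(s/a)$ gives a non-negative multiple of $-\psi'(s/a)\,\Ham s$, which is non-negative.
\item The derivative of $1-q^2$ gives exactly~$b_0$.
Indeed, on the support of~$\Ham q$ we have $\abs{s}\le\abs{\xi_x}\le2a$, so that $a\psi(s/a)=s$ and $t_1=1$.
\item The derivative of~$t^2t_1^2$ gives a term of size $O(a\abs{\xi_x}/\lambda)$.
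Indeed, $\abs{\Ham t}\lesssim\abs{\xi_x}/\lambda$, while $t\,\Ham t_1$ is bounded and supported in $\{\abs{\xi_x}\ge\lambda\}$.
\end{itemize}
The last term vanishes unless $\abs{\xi_x}\ge a$ and $\abs{\xi}\le4\lambda$.
Therefore
\begin{equation}
\label{eq:positive}
b_1-b_0+Cp^2\ge0,
\end{equation}
where
\begin{equation}
p=\Big(\frac{a\abs{\xi_x}}{\lambda}\Big)^{1/2}\big(1-\chi(2\abs{\xi_x}/a)\big)\,\chi(\abs{\xi}/(4\lambda))\in\Sym(a^{1/2}).
\end{equation}

Let $P=\Op(p)$.
Then $\norm{PU'}^2\lesssim a\norm{U'}^2$.
For this~$p$ the symbols~$p_j$ of~\eqref{eq:division} lie in the smaller class $\Sym(\lambda^{-1/2})$.
So $P-\sum_j\Op(p_j)Z_j$ is in $\Psi(\lambda^{-1/10})$, and it is supported in $\{\abs{\xi_x}\ge a/2\}$.
Applying lemma~\ref{lma:elliptic} to this remainder, we get $\norm{PU}\lesssim\lambda^{-1/2}W$.
Thus
\begin{equation}
\label{eq:P}
\norm{Pu}^2\lesssim\mathcal{E}.
\end{equation}

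The operator $B_2=B_1-B_0+CP^*P\in\Psi(\lambda^{7/5})$ has a non-negative principal symbol by~\eqref{eq:positive}, and $B_2-J^*B_2J$ is negligible.
Property~\ref{s4} applied to~$Ju$ and estimate~\eqref{eq:high} give
\begin{equation}
\re(B_2u,u)\gtrsim-\lambda^{4/5}W^2/a^2=-\lambda^{-11/10}W^2\ge-\mathcal{E}.
\end{equation}
With~\eqref{eq:step2} and~\eqref{eq:P} this shows that $\re(B_0u,u)\lesssim\mathcal{E}$.
The lemma follows from~\eqref{eq:step1}.
\end{proof}

\appendix

\section{The solenoidal gauge}
\label{app:gauge}

We include the usual argument to point out that Killing fields, which may be present when there is a flat factor, cause no trouble.

\begin{proof}[Proof of lemma~\ref{lma:gauge}]
Fix $\alpha\in(0,1)$.
Let~$\mathcal{X}^k$ be the space of~$C^{k,\alpha}$ vector fields that are $L^2$-orthogonal to the Killing fields of~$g_0$, and let $\Phi_Y(x)=\exp_xY(x)$.
The divergence of a symmetric $2$-tensor field is orthogonal to all Killing fields.
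Hence $(Y,g)\mapsto\operatorname{div}(\Phi_Y^*g)$ is a~$C^1$ map from a neighborhood of~$(0,g_0)$ in $\mathcal{X}^{m+1}\times C^{m+2}$ to~$\mathcal{X}^{m-1}$, and it vanishes at~$(0,g_0)$.

Its derivative in~$Y$ at this point sends~$Y$ to the divergence of the Lie derivative of~$g_0$ along~$Y$.
This operator is elliptic and self-adjoint, and its kernel consists of the Killing fields.
It is thus an isomorphism $\mathcal{X}^{m+1}\to\mathcal{X}^{m-1}$.
The implicit function theorem gives a solution~$Y$ of $\operatorname{div}(\Phi_Y^*g)=0$ that tends to zero as $g\to g_0$.
The equation is elliptic near~$(0,g_0)$, so~$Y$ is smooth when~$g$ is.
For small~$Y$ the maps~$\Phi_{\sigma Y}$, $0\le\sigma\le1$, form an isotopy from the identity to $\Phi=\Phi_Y$.
\end{proof}

\end{document}
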